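\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Mythm}{Theorem}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\J}{\mathcal J}
\newcommand{\w}{\mathbf w}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Hr}{H_{\rm reg}}
\newcommand{\Hl}{H_{\rm large}}
\newcommand{\Ha}{H_{\rm all}}
\newcommand{\Hf}{H_{\rm aff}}

\begin{document}
\title[Non-removable Cantor Julia sets]{On non-removable Cantor Julia sets of dimension less than two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cantor sets, Julia sets, Quasiconformal maps, Removability}
\subjclass[2020]{Primary 37F10, Secondary 30C62, 30F25.}

\begin{abstract}
In every sufficiently large degree we construct a polynomial whose Julia set is a Cantor set of Hausdorff dimension less than two, and whose basin of infinity is conformally equivalent to a bounded domain. This Julia set is removable neither for quasiconformal maps nor for continuous Sobolev functions. Thus a dynamical Cantor set of zero area need not be determined, even topologically, by the conformal structure of its complement.
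\end{abstract}
\maketitle

\section{Introduction}
For a Cantor set $E\subset\Ch$ we write $X_E=\Ch\setminus E$. The set $E$ is \emph{quasiconformally removable} if every quasiconformal embedding of $X_E$ into $\Ch$ extends to a quasiconformal self-map of $\Ch$. For such sets, the quasiconformal classification of the Riemann surfaces $X_E$ and that of the sets $E$ are the same problem.

Shiga \cite{Sh2} proved that the Cantor Julia set of a hyperbolic rational map is quasiconformally removable, and that its complement is quasiconformally equivalent to the complement of the middle-third Cantor set. For cubic polynomials, removability does not require hyperbolicity. Branner and Hubbard \cite{BH} surround each point of a cubic Cantor Julia set by annuli in the Fatou set whose moduli have infinite sum. By McMullen's criterion (\cite{Mc}, Theorem 2.16) the set then has \emph{absolute area zero}: every conformal image of its complement has full measure. Qiu and Yin \cite{QY} and Kozlovski and van Strien \cite{KS} characterized the Cantor Julia sets of polynomials of any degree, but the annuli in their proofs may meet the Julia set.

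It is natural to ask whether Cantor Julia sets are always removable, at least when they have zero area. We show that they are not.

\begin{Mythm}\label{T1}
For every sufficiently large $d$ there is a polynomial $f$ of degree $d$ whose Julia set $\J$ has the following properties.
\begin{enumerate}
\item $\J$ is a Cantor set and $\dim_H\J<2$.
\item $X_\J$ is conformally equivalent to a bounded domain in $\C$.
\end{enumerate}
\end{Mythm}

\begin{Mythm}\label{T2}
The polynomial $f$ in Theorem \ref{T1} can be chosen so that also the following hold.
\begin{enumerate}
\item There is a critical point $c\in\J$ such that, for each $r>0$, the family of Jordan curves in $X_\J\cap\{|z|<r\}$ surrounding $c$ has finite modulus.
\item There is a compactly supported continuous function on $\C$ which belongs to $W^{1,2}(\C\setminus\J)$ but not to $W^{1,2}(\C)$.
\end{enumerate}
\end{Mythm}

By Theorem \ref{T2} (1), no choice of disjoint annuli in $X_\J\cap\{|z|<r\}$ surrounding $c$ has an infinite sum of moduli. So the Branner--Hubbard argument cannot be carried out inside the Fatou set in general.

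In the corollaries below, $\J$ is this Julia set.

\begin{Cor}\label{C1}
$\J$ is not quasiconformally removable. It has zero area, but not absolute area zero. Some conformal map of $X_\J$ has no continuous extension to some point of $\J$.
\end{Cor}

In contrast, conformal maps of a Fatou set extend continuously to the conical Julia set \cite{Sh1}.

\begin{Cor}\label{C2}
$X_\J$ is not quasiconformally equivalent to $X_E$ for any quasiconformally removable Cantor set $E$.
\end{Cor}

The next corollary uses a recently announced theorem (Proposition \ref{P:OA}). Nothing else in the paper depends on that theorem.

\begin{Cor}\label{C3}
Granting Proposition \ref{P:OA}, there is a homeomorphism of $\Ch$ which is conformal on $X_\J$ and is not quasiconformal.
\end{Cor}

Removability of Julia sets under various dynamical hypotheses was proved by Jones \cite{Jo}, Kahn \cite{Ka}, and Graczyk and Smirnov \cite{GS}. The non-removable Julia sets that we have found in the literature all contain continua. Examples are Cantor sets of circles (see \cite{Yo}) and the quadratic Julia sets of positive area in \cite{BC, AL}. Non-removable Cantor sets of zero area, without dynamics, go back to Ahlfors and Beurling \cite{AB}. For Cantor Julia sets in general we refer to the survey \cite{FV}.

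Our polynomial has three recurrent critical points of high order. Shrinking circles $S_1,S_2,\dots$ surround these points in cyclic order. Most points just outside $S_m$ are carried by an iterate close to $S_{m-1}$, and most points just inside $S_m$ are carried close to $S_{m+2}$. They arrive on the two sides of the new circle equally often, so $m$ performs a random walk with positive drift.

We also arrange that a small fixed proportion of the points land deep enough inside $S_m$ to be thrown back by a large number $D$ of steps. These long falls reverse the drift and make the dimension less than two. However, the regions responsible for the falls can be collapsed to points, at a cost in Dirichlet energy which does not depend on $D$. For extremal length, therefore, the drift remains positive.

The use of a random walk on the scales around a critical point of high order is due to Bruin, Keller, Nowicki and van Strien \cite{BKNS}. Nowicki and van Strien proposed it for the study of Julia sets, and related ideas appear in \cite{LS, AL}.

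\section{Preliminaries}
\subsection{Generalized polynomial-like maps}
Let $V$ be a round disc, and let $U$ be a finite union of smooth Jordan domains with disjoint closures in $V$. Let $F:U\to V$ be holomorphic and proper on each component, of total degree $d\ge2$. Let $K$ be the compact set of points whose orbits never leave $U$.

\begin{Pro}[\cite{DH}; \cite{LM}, \S7]\label{P:str}
There are a polynomial $f$ of degree $d$ and a quasiconformal self-map of $\C$ which conjugates $F$ to $f$ near $K$ and maps $K$ onto the filled Julia set of $f$.
\end{Pro}

\begin{Pro}[\cite{QY, KS}]\label{P:QY}
If no component of the filled Julia set of a polynomial is both periodic and contains a critical point, then the filled Julia set is a Cantor set. In particular it equals the Julia set.
\end{Pro}

\subsection{Removable sets and modulus}
Quasiconformal self-maps of $\C$ preserve each of the following: that a compact set has Hausdorff dimension less than two (see \cite{As}), that a curve family has finite modulus, and that a compactly supported continuous function is in $W^{1,2}$ of a given open set. The next lemma is classical.

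\begin{lemma}\label{L:slit}
Let $E\subset\C$ be a Cantor set and $c\in E$. Suppose that, for each $r$, the Jordan curves in $X_E\cap\{|z|<r\}$ surrounding $c$ form a family of finite modulus. Then $X_E$ carries a bounded univalent function.
\end{lemma}
\begin{proof}
Exhaust $X_E$ by smoothly bounded domains $X_k$ containing $\{|z|\ge r/2\}$, with $r$ fixed. There is a conformal map $\phi_k(z)=1/z+O(z^{-2})$ of $X_k$ onto a disc $\{|w|<\varrho_k\}$ with finitely many concentric circular slits, such that the boundary curve around $c$ corresponds to the outer circle (\cite{Ne}, Chapter VII).

By Koebe's theorem, $|\phi_k|<r_0$ on $\{|z|\ge r\}$ with $r_0$ independent of $k$. All but finitely many of the circles $|w|=t$ with $r_0<t<\varrho_k$ correspond to curves of the given family. Hence $\frac1{2\pi}\log(\varrho_k/r_0)$ is at most its modulus. So the $\phi_k$ are uniformly bounded, and any limit is bounded and univalent.
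\end{proof}

\begin{Pro}[\cite{OA}, Theorem 5.1, as stated in \cite{Nt}, \S1.3]\label{P:OA}
Let $E\subset\C$ be compact and totally disconnected. Suppose that every homeomorphism of $\C$ which is conformal off $E$ is affine. Then every continuous function on $\C$ which is in $W^{1,2}(\C\setminus E)$ is in $W^{1,2}(\C)$.
\end{Pro}

\subsection{Notation}
We fix $\beta=10^{-4}$ and $D=30000$. For a large integer $\ell$ we put
\[
L=\log\ell,\qquad R=e^{\sqrt L},\qquad N(t)=\Bigl\lfloor \frac{t\ell}{\log(\ell R)}\Bigr\rfloor .
\]
The constants $C$, and those implicit in $O(\cdot)$ and $\asymp$, are absolute. The symbol $o(1)$ refers to $\ell\to\infty$, uniformly in all other data.

If $B$ is a disc, $tB$ is the concentric disc with $t$ times its radius. The \emph{width} of an annulus $A=\{r_1<|z-c|\le r_2\}$ is $\ell\log(r_2/r_1)$. We write $\langle h\rangle_A$ for the mean of $h$ over $A$ with respect to $dA/|z-c|^2$. We put $\Lip g(z)=\limsup_{z'\to z}|g(z')-g(z)|/|z'-z|$.

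We use Koebe's theorems in the following form. If $g$ is univalent on $B(x,r)$, then its image contains $B(g(x),|g'(x)|r/4)$. For $|z-x|\le 2r/3$, both $g'(z)/g'(x)$ and $(g(z)-g(x))/(g'(x)(z-x))$ have modulus $\asymp1$ and equal $1+O(|z-x|/r)$.

\section{Construction of the Cantor set}
\noindent{\bf Step 1: The family.}
Put $V=B(0,R^4)$, $W_0=B(0,R^5)$ and $c_m=R^2e^{2\pi\sqrt{-1}\,m/3}$, so that $c_{m+3}=c_m$. Let $q(z)$ be the distance from $z$ to $\{c_1,c_2,c_3\}$. Define
\[
\alpha_{i,\rho}(z)=c_i+\rho\Bigl(1+\frac z{\ell R^5}\Bigr).
\]
Write the prescribed degree as $d=3\ell+6+e$ with $e\in\{0,1,2\}$. We use the six maps $\alpha_{i,\rho}$ with $i\in\{1,2,3\}$ and $\rho\in\{\sqrt R,R\}$, together with $e$ of the maps $\alpha_{i,-R}$.

Given $v_1,v_2,v_3\in\frac12V$, define $F$ by
\begin{align*}
F(z)&=v_i+(z-c_i)^\ell &&\text{on } U_i=\{z: v_i+(z-c_i)^\ell\in V\},\\
F&=\alpha^{-1} &&\text{on the \emph{affine components} }\alpha(V).
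\end{align*}
Let $U$ be the union of these domains. Then $B(c_i,1)\subset U_i\subset B(c_i,1+o(1))$, and $F:U\to V$ is a map of degree $d$ as in \S2.1.

\medskip\noindent{\bf Step 2: Letters and words.}
We prescribe the critical orbits by infinite words in inverse branches. These branches depend on the $v_i$. So we first define them in terms of a parameter $a=(a_m)_{m\ge1}\in\overline{\mathbb D}^{\mathbb N}$, without reference to $F$.

For each $m\ge1$ we shall define a number $s_m>0$, a point $u_m$, and maps $\gamma_m$, $\zeta_m$, $\delta_{m,k}$ $(0\le k\le D+2)$, called the \emph{letters of index $m$}. Each letter $b$ comes with a disc $W(b)$ of radius $r(b)$, and is univalent on $2W(b)$. The discs are as follows.
\begin{itemize}
\item $W(\gamma_m)=B(c_m,Rs_m/4)$.
\item For $m\le3$, $W(\zeta_m)=W(\delta_{m,k})=W_0$.
\item For $m\ge4$, $W(\zeta_m)=W(\delta_{m,0})=B(c_{m-1},s_{m-1}/4)$.
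\item For $m\ge4$ and $k\ge1$, $W(\delta_{m,k})$ has radius $\sqrt R\,s_{m-1}/4$. Its center is the image under $\delta_{m-1,k-1}$ of the center of $W(\delta_{m-1,k-1})$.
\end{itemize}
Put $\rho(\gamma_m)=s_m$, $\rho(\delta_{m,k})=\sqrt R\,s_m$ and $\rho(\zeta_m)=Rs_m$. We shall have
\begin{gather}
s_1=s_2=s_3=1,\qquad s_m=(1+o(1))R^{-4}s_{m-3},\label{e:s}\\
|b-c_m|=(1+o(1))\rho(b),\qquad |b'|\asymp\frac{\rho(b)}{\ell\, r(b)}\quad\text{on }2W(b),\label{e:b}
\end{gather}
for every letter $b$ of index $m$.

Let $N_1=N(\ell^{-\beta})$ and $N_2=N(2\sqrt L)$. Put $n^*=n+2-D$ if $n>D$, and $n^*=n+2$ if $n\le D$. Define the word
\[
\w_n=\zeta_n\ \gamma_{n+2}^{N_1}\ \bigl[\delta_{n+2,D+2}\,\delta_{n+1,D+1}\cdots\delta_{n-D,0}\bigr]\ \gamma_{n^*}^{N_2}\ \gamma_{n+2}^{N_2}\ \delta_{n+2,1}\,\delta_{n+1,0},
\]
where the bracket is omitted if $n\le D$. The three displayed powers are called the \emph{runs} of $\w_n$. A word also denotes the composition of its letters.

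Let $b$ be followed by $\tilde b$ in $\w_n\w_{n+3}$. Checking the cases with \eqref{e:s}, \eqref{e:b} and $3\mid D$, we find
\begin{equation}\label{e:next}
\tilde b(2W(\tilde b))\subset o(1)\,W(b),\qquad R^{-C}\le \rho(\tilde b)/r(b)\le C .
\end{equation}
The last ratio equals $4/R$ inside a run. Thus every subword is univalent on the doubled disc of its last letter.

Suppose that a subword $b_1\cdots b_p$ of $\w_n$ has $N$ letters of type $\gamma$. Since $N=O(\ell/\sqrt L)$ and $p=N+O(1)$, multiplying the estimates \eqref{e:b} gives
\begin{equation}\label{e:word}
\log\frac{r(b_p)\,|(b_1\cdots b_p)'|}{\rho(b_1)}=-N\log(\ell R)+O(\ell/\sqrt L).
\end{equation}

\medskip\noindent{\bf Step 3: Definition of the letters.}
Let $z_m$ be the center of $W(\zeta_m)$ plus $a_m\,r(\zeta_m)$. For $m\le 3$ put $\Psi_m=\mathrm{id}$ and
\[
\zeta_m=\alpha_{m,R},\quad \delta_{m,k}=\alpha_{m,\sqrt R},\quad u_m=\zeta_m(z_m),\quad \gamma_m(z)=c_m+(z-u_m)^{1/\ell}.
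\]
These letters satisfy \eqref{e:b}.

Let $m\ge4$, and suppose that everything of smaller index has been defined. Take $i\in\{1,2,3\}$ with $i\equiv m \pmod 3$, and put
\[
\Psi_m=\w_i\w_{i+3}\cdots\w_{m-3},\qquad s_m=|\Psi_m'(c_m)|^{1/(\ell-1)} .
\]
Only letters of index less than $m$ occur here, and $\Psi_m$ is univalent on $B(c_m,s_{m-3}/2)$. By Koebe's theorem, $|\Psi_{m-3}'|\asymp s_{m-3}^{\ell-1}$ on the image of $\zeta_{m-3}$. By \eqref{e:word}, $\log|\w_{m-3}'|=-4\ell\sqrt L+O(\ell/\sqrt L)$. This gives \eqref{e:s}.

For $t\in\{\frac12,1,\frac32\}$ define the word $\Phi_{m,t}$ by
\[
\Psi_m=\Phi_{m,t}\ \gamma_{m-1}^{N(t\sqrt L)}\,\delta_{m-1,1}\,\delta_{m-2,0}.
\]
It is univalent on $2W(\gamma_{m-1})$. Let $u\in B(c_m,R^2s_m)$ and $v=\Psi_m(u)$. Then $v=\Phi_{m,t}(x)$ for a point $x\in\gamma_{m-1}(W(\gamma_{m-1}))$. We have $|\Psi_m'(u)|s_m\asymp s_m^\ell$. Applying \eqref{e:word} to the letters after $\Phi_{m,t}$, we get
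\begin{equation}\label{e:Phi}
|\Phi_{m,t}'(x)|\,s_{m-1}=\bigl((1+o(1))R^ts_m\bigr)^\ell .
\end{equation}
Now set
\begin{equation}\label{e:def}
\begin{aligned}
\zeta_m&=c_m+(\Phi_{m,1}-v)^{1/\ell},\\
\delta_{m,k}&=c_m+(\Phi_{m,1/2}-v)^{1/\ell},\\
\gamma_m&=c_m+(\Psi_m-v)^{1/\ell}.
\end{aligned}
\end{equation}
The first two lines make sense for every $u$ as above. We use the third only for the value $u=u_m$ chosen below, for which $|u_m-c_m|=(1+o(1))Rs_m$.

In each line the letter has the form $b=c_m+(\Theta-\Theta(x))^{1/\ell}$, where $x=u_m$ in the third line. We have $|z-x|\asymp r(b)$ for $z\in 2W(b)$, and $\Theta$ is univalent on a disc about $x$ of radius at least $C^{-1}\sqrt R\,r(b)$. Hence $b$ is univalent on $2W(b)$, and
\[
\Theta(z)-\Theta(x)=(1+o(1))\Theta'(x)(z-x),\qquad \frac{b'(z)}{b(z)-c_m}=\frac{1+o(1)}{\ell(z-x)} .
\]
Together with \eqref{e:Phi} this proves \eqref{e:b}. For $\gamma_m$ it gives more precisely
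\begin{equation}\label{e:wall}
|\gamma_m-c_m|=\bigl(1+O(\sqrt L/\ell)\bigr)s_m .
\end{equation}
The constants do not deteriorate in the induction. Indeed, those in the derivative bound of \eqref{e:b} come directly from the last displayed formula for $b'$, and the $o(1)$ terms for smaller indices were used only up to a factor $2$.

We choose all the roots continuously in $(a,u,z)$. This is possible because, after affine normalization of the discs, these variables range over a convex set. The map $u\mapsto\zeta_m(z_m)$ is then holomorphic from $B(c_m,R^2s_m)$ into $B(c_m,2Rs_m)$. By Cauchy's estimate it is a contraction of the closure of the smaller disc. Let $u_m$ be its fixed point, and put $u=u_m$ in \eqref{e:def}. This completes the induction. Everything depends continuously on $a$, and $u_m=\zeta_m(z_m)$ for all $m$.

\medskip\noindent{\bf Step 4: Choosing the parameter.}
Write $\w_n=\zeta_n\widetilde\w_n$. The point $\widetilde\w_n(u_{n+3})$ lies in $W(\zeta_n)$, so it equals the center of this disc plus $\tilde a_n\, r(\zeta_n)$ with $|\tilde a_n|\le1$. The map $a\mapsto\tilde a$ is a continuous self-map of the compact convex set $\overline{\mathbb D}^{\mathbb N}$. By the Schauder--Tychonoff theorem it has a fixed point.

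We fix such an $a$. Then $u_n=\w_n(u_{n+3})$ for all $n$, so $\Psi_m(u_m)$ depends only on the residue $i$ of $m$. We take this value as $v_i$. From now on $F$ is the resulting map and $K$ is its non-escaping set. Let $\mathcal S$ be the union of the sets $b(W(b))$ over all letters $b$.

\begin{lemma}\label{L:orb}
For each letter $b$ there is $n\ge1$ such that, for $z\in W(b)\cap V$, we have $F^n(b(z))=z$ and $F^k(b(z))\in\mathcal S$ for $0\le k<n$. The points $v_i$ belong to $K$, and their orbits lie in $\mathcal S$.
\end{lemma}
\begin{proof}
For an affine letter, $F\circ b=\mathrm{id}$ on $V$. For any other letter, $F\circ b$ is a (possibly empty) word in letters of smaller index, by \eqref{e:def}. So the first statement follows by induction on the index. The second follows from $v_i=\Psi_m(u_m)$, which holds for all $m\equiv i$.
\end{proof}

\medskip\noindent{\bf Step 5: Annuli and cells.}
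Fix $i\in\{1,2,3\}$ and write $\w_i\w_{i+3}\cdots=b_1b_2\cdots$. We suppress $i$ from the notation. Put $\Theta_0=\mathrm{id}$, and put $\Theta_j=b_1\cdots b_j$ and $W_j=W(b_j)$ for $j\ge1$. Let $r_j$ be the radius of $W_j$, and define
\[
x_j=\Theta_j^{-1}(v_i),\qquad d_j=\frac{|\Theta_j'(x_j)|\,r_j}{100},\qquad A_j=\{z: d_{j+1}<|z-c_i|^\ell\le d_j\}.
\]
We have $x_j\in b_{j+1}(W_{j+1})\subset\mathcal S$ and $x_j\in o(1)W_j$. By \eqref{e:b},
\begin{equation}\label{e:d}
d_{j+1}/d_j\asymp q(x_j)/(\ell r_j).
\end{equation}
The annuli $A_j$ lie in $B(c_i,2)$ and cover $U_i\setminus\{c_i\}$. We say that $A_j$ \emph{belongs} to the letter $b_{j+1}$, and its \emph{index} is the index of that letter.

On $A_j$ define
\[
G(z)=\Theta_j^{-1}\bigl(v_i+(z-c_i)^\ell\bigr).
\]
By Koebe's theorem this formula defines a map into $W_j$ on the whole disc $|z-c_i|^\ell\le 3d_j$, and $\Theta_j^{-1}$ has bounded distortion there. By Lemma \ref{L:orb}, one of the following holds for $z$ in this disc.
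\begin{itemize}
\item $G(z)\in V$. Then $G(z)=F^n(z)$ for some $n\ge1$, and $F^k(z)\in\mathcal S$ for $1\le k<n$.
\item $G(z)\notin V$, which can happen only if $W_j=W_0$. Then the orbit of $z$ leaves $U$, and $F^k(z)\in\mathcal S$ for all $k\ge1$ for which it is defined.
\end{itemize}

We cut each $A_j$ into concentric annuli of width between $1$ and $2$, called \emph{cells}. They have the same index as $A_j$. If a cell $Q\subset A_j$ has outer radius $\varrho$, we put
\[
r_Q=\varrho^\ell/|\Theta_j'(x_j)|,\qquad \sigma_Q=r_Q/q(x_j).
\]
Thus $G(Q)$ is a ring around $x_j$ of size $\asymp r_Q$. The cell is \emph{large} if $\sigma_Q\ge L^6/\ell$, and \emph{small} otherwise.

Call $j$ \emph{marked} if $\Theta_j$ is one of the words $\Phi_{m,1/2}$, $\Phi_{m,1}$. Call $A_j$ \emph{regular} if $b_j$ lies in a run, and $j$ is at distance at least $L$ from both ends of that run and from all marked positions. If $A_j$ is regular of index $m$, then $b_j=b_{j+1}=\gamma_m$. So $r_j=Rs_m/4$, and \eqref{e:wall} applies to $x_j$.

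\begin{lemma}\label{L:geo}
\begin{enumerate}
\item $A_j$ has width $L+O(\sqrt L)$. Along its cells, $\sigma_Q$ decreases from a value in $[C^{-1},R^C]$ to a value $\asymp1/\ell$.
\item A cell meeting the circle $|z-c_m|=r$ has index $m+O\bigl(1+|\log(r/s_m)|/\sqrt L\bigr)$.
\item Put $\lambda=\log(|z-c_m|/s_m)$. The three regions
\[
CL/\ell\le\lambda\le1,\qquad -\tfrac12\ell^{-\beta}\le\lambda\le-CL/\ell,\qquad -1\le\lambda\le-2\ell^{-\beta}
\]
are covered by annuli $A_j$ of index $m-1$, $m+2$ and $m^*$, respectively. The only exception is that, for $m\le3$, the first region lies outside $U$.
\item The irregular $A_j$ meeting an annulus of width at most $\ell$ centered at $c_i$ have total width $O(L^2)$.
\item If an annulus of width at most $\sqrt L/20$ centered at $c_i$ meets $\mathcal S$, then it meets no small cell.
\item If $y$ lies in a regular annulus, then $B_y:=B(y,L^2q(y)/(4\ell))$ is disjoint from $\mathcal S$.
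\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{e:next} and \eqref{e:d}. If $\Theta_j=\Psi_n$, then $d_j=R^{O(1)}s_n^\ell$. So the annuli belonging to the letters of $\w_n$ fill the region between the radii $(1+O(\sqrt L/\ell))s_{n+3}$ and $(1+O(\sqrt L/\ell))s_n$. Their indices are $n+O(1)$, and only $O(L)$ of them are irregular. This gives (2) and (4).

The first run of a word contributes width $(1+o(1))\ell^{1-\beta}$. Each of the other two contributes $(2+o(1))\ell\sqrt L$, and the remaining letters contribute $O(L)$. This gives (3).

Let $b$ be a non-affine letter. Then $F\circ b=\Theta_j$, where $j$ is marked or $\Theta_j=\Psi_m$. By Step 3, $b(W(b))$ lies in cells of $A_j$ with $r_Q\asymp r(b)$, and
\[
C^{-1}q(x_j)\le r(b)\le Cr_j/\sqrt R .
\]
Moving by width $\sqrt L/20$ changes $r_Q$ by a factor of at most $CR^{1/20}$. So we remain in $A_j$, among large cells. A regular annulus is separated from this $A_j$ by width at least $L^2/2$. Finally, the images of affine letters lie in $\{q\ge\sqrt R/2\}$. This proves (5) and (6).
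\end{proof}

\medskip\noindent{\bf Step 6: Total disconnectedness.}
\begin{Pro}\label{P:cantor}
$K$ is a Cantor set.
\end{Pro}
\begin{proof}
We construct Jordan curves $\Gamma_m\subset W(\gamma_m)\setminus K$ which surround $c_m$ and $\gamma_m(W(\gamma_m))$. For $m\le3$ take the circle $|z-c_m|=2$.

Let $m\ge4$ and $i\equiv m$. Write $v_i=\Phi_{m,3/2}(x)$. The set $\gamma_{m-1}(W(\gamma_{m-1}))$ contains a disc of radius $\asymp s_{m-1}/\ell$ about $x$. Hence $\Gamma_{m-1}$ surrounds $x$, at distances between $C^{-1}s_{m-1}/\ell$ and $Rs_{m-1}$. By \eqref{e:Phi}, the preimage of $\Phi_{m,3/2}(\Gamma_{m-1})$ in $U_i$ is a Jordan curve $\Gamma'$ around $c_m$ on which $|z-c_m|=(1+o(1))R^{3/2}s_m$.

So $\Gamma'$ surrounds $u_m$ and $W(\gamma_m)$. Let $\Gamma_m$ be the preimage of $\Psi_m(\Gamma')$ in $U_i$. It surrounds the required sets, and $|z-c_m|=(1+o(1))s_m$ on it. Both curves avoid $K$ by Lemma \ref{L:orb}.

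Since $\Gamma_m$ shrinks to a point, $\{c_i\}$ is a component of $K$. It is not periodic, because the orbit of $v_i$ lies in $\mathcal S$ and $c_i\notin\mathcal S$. Now apply Propositions \ref{P:str} and \ref{P:QY}.
\end{proof}

\section{Mean values on annuli}
We prove two estimates, which will be used both for the dimension and for the energy. Fix weights $\omega_m>0$ $(m\ge0)$ with $\omega_0\asymp1$ and $\frac12\le\omega_{m+1}/\omega_m\le2$. Let $h\ge0$ be a bounded Borel function on $\C\setminus\{c_1,c_2,c_3\}$. Define
\begin{itemize}
\item $\Hr=\sup\langle h\rangle_{A}/\omega_m$ over the regular annuli $A$;
\item $\Hl=\sup\langle h\rangle_Q/\omega_m$ over the large cells $Q$;
\item $\Ha=\sup\langle h\rangle_Q/\omega_m$ over all cells $Q$;
\item $\Hf$, the largest area mean of $h$ on an affine component.
\end{itemize}
In each case $m$ is the index of the annulus or cell. We assume that $\Ha<\infty$, and that the following hold almost everywhere for some constant $M$.
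\begin{itemize}
\item[(H1)] On $B(c_i,2)$, $h$ is invariant under rotation about $c_i$ by $2\pi/\ell$. Outside $U$, $h\le M$.
\item[(H2)] On $A_j$ of index $m$, \ $h\le M\omega_m+49\bigl(1+|G-x_j|/q\circ G\bigr)^{1/2}\,h\circ G$.
\item[(H3)] On the affine components, \ $h\le2(1+1/q\circ F)^{1/2}\,h\circ F$.
\end{itemize}
We write $M'$ for constants depending only on $\ell$, $F$ and $M$.

\begin{lemma}\label{L:crude}
$\Ha+\Hf\le C\Hr+M'$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:geo} (2), the cells at distance $\asymp e^{-k}$ from $c_i$ have weight at most $Ce^{k/2}$. Hence
\begin{equation}\label{e:Ui}
\int_{U_i}q^{-1/2}h\,dA\le C\Ha .
\end{equation}
Averaging (H3) gives $\Hf\le M'+CR^{-8}(\Ha+\Hf)$, and so
\begin{equation}\label{e:aff}
\Hf\le M'+o(1)\Ha .
\end{equation}

Let $\hat h$ equal $h$ on the cells and $0$ elsewhere. Let $\Omega$ be an annulus centered at some $c_i$, of width $N\in[1,\ell]$, which meets a cell of index $m$. All cells meeting $\Omega$ have index $m+O(1)$. We claim that
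\begin{align}
\langle\hat h\rangle_\Omega&\le C\omega_m(\Hr+o(1)\Ha)&&\text{if }N\ge L^5,\label{e:W1}\\
\langle\hat h\rangle_\Omega&\le C\omega_m(\Hl+o(1)\Ha)&&\text{if }\Omega\text{ meets }\mathcal S.\label{e:W2}
\end{align}
By Lemma \ref{L:geo} (1) and (4), the cells in $\Omega$ make up complete regular annuli, apart from width $O(L^2)$. This proves \eqref{e:W1}. If $N\le\sqrt L/20$, then \eqref{e:W2} follows from Lemma \ref{L:geo} (5). Otherwise, note that the small cells of each $A_j$ have total width $O(\log L)$. Those meeting $\Omega$ thus have total width $O((1+N/L)\log L)=o(N)$, and \eqref{e:W2} follows again.

Now let $Q\subset A_j$ be a cell of index $m$. Put $x=x_j$, $r=r_Q$ and $B=B(x,2r)\subset W_j$. The map $G$ carries the mean on $Q$ to a measure on $B$ with density at most $C/r^2$. By (H2),
\[
\langle h\rangle_Q\le M\omega_m+\frac C{r^2}\int_B(1+r/q)^{1/2}h\,dA .
\]
We split the last term according to the parts of $B$. Take $i\equiv m$. If $m$ exceeds an absolute constant, then $B\subset U_i$. Otherwise $\omega_m\asymp1$, and three further parts may occur.
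\begin{itemize}
\item The part outside $U$ contributes at most $M'$.
\item An affine component has radius at most $1/\ell$. If it meets $B$, then $r\ge C^{-1}/\ell$, so it contributes at most $C\Hf$.
\item A domain $U_{i'}$ with $i'\ne i$ meets $B$ only if $r\ge R^2/4$. By \eqref{e:Ui} it contributes $o(1)\Ha$.
\end{itemize}
By \eqref{e:aff}, these parts contribute at most $\omega_m(M'+o(1)\Ha)$ in total.

It remains to estimate the part $B\cap U_i$. Suppose first that $\sigma_Q\ge1/10$. Then $B\subset B(c_m,12r)$ and $r=R^{O(1)}s_m$. Cut this larger disc into the annuli
\[
12re^{-k-1}<|y-c_m|\le12re^{-k}\qquad(k\ge0),
\]
each of width $\ell$. The cells meeting the $k$-th annulus have weight at most $Ce^{k/2}\omega_m$, by Lemma \ref{L:geo} (2). So \eqref{e:W1} bounds the contribution by
\[
C\sum_{k\ge0}e^{-2k}e^{k/2}e^{k/2}\,\omega_m(\Hr+o(1)\Ha).
\]

Suppose next that $\sigma_Q<1/10$. Then $B$ lies in a sector of an annulus $\Omega$ centered at $c_m$, of width $\max(1,5\ell\sigma_Q)$. We may take the angle of the sector to be a multiple of $2\pi/\ell$ and comparable to $\sigma_Q$. By (H1) the contribution is at most $C\langle\hat h\rangle_\Omega$. The cells meeting $\Omega$ have index $m+O(1)$. If $Q$ is large, we apply \eqref{e:W1}. If $Q$ is small, we apply \eqref{e:W2}, which is allowed because $x\in\Omega\cap\mathcal S$.

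Altogether,
\[
\Hl\le C\Hr+o(1)\Ha+M',\qquad \Ha\le C\Hl+o(1)\Ha+M'.
\]
Since $\Ha$ is finite, the lemma follows from these inequalities and \eqref{e:aff}.
\end{proof}

In the rest of the paper, $\mathcal E_m$ denotes any quantity bounded by $(o(1)\Hr+M')\omega_m$. By Lemma \ref{L:crude}, $o(1)\omega_m\Ha$ is such a quantity.

\begin{lemma}\label{L:sharp}
Let $Q$ be a cell of a regular annulus of index $m$, with $L^6/\ell\le\sigma_Q\le1/L$. Put $Q^+=\{z\in Q:|G(z)-c_m|\ge s_m\}$ and $Q^-=Q\setminus Q^+$. Then
\begin{align*}
\langle 1_{Q^+}\,h\circ G\rangle_Q&\le\tfrac12\omega_{m-1}\Hr+\mathcal E_m,\\
\langle 1_{Q^-}\,h\circ G\rangle_Q&\le\tfrac12\omega_{m+2}\Hr+\mathcal E_m&&\text{if }\sigma_Q\le\ell^{-\beta}/L,\\
\langle 1_{Q^-}\,h\circ G\rangle_Q&\le\tfrac12\omega_{m^*}\Hr+\mathcal E_m&&\text{if }\sigma_Q\ge L\ell^{-\beta}.
\end{align*}
\end{lemma}
\begin{proof}
Let $Q\subset A_j$ have width $N$, and put $x=x_j$ and $r=r_Q$. By Koebe's theorem, the ring $G(Q)$ differs by $o(r)$ from the round annulus $e^{-N}r\le|y-x|\le r$. The image under $G$ of the mean on $Q$ has density $(1+o(1))/(2\pi N|y-x|^2)$. By \eqref{e:wall} and the bounds on $\sigma_Q$, the circle $|y-c_m|=s_m$ differs near the ring by $o(r)$ from a line through $x$.

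Cover the ring by boxes with disjoint interiors, as follows. Each box is a sector of an annulus $\Omega$ of width $L^5$ centered at $c_m$. Its angle is a multiple of $2\pi/\ell$ and is comparable to $L^5/\ell$. No box crosses the circle $|y-c_m|=s_m$. The boxes have diameter $o(r)$, so the density is constant on each of them up to a factor $1+o(1)$. With respect to this density, the boxes on either side of the circle have total mass $\frac12+o(1)$.

By (H1), the area mean of $h$ on a box is $(1+o(1))\langle h\rangle_\Omega$. This is always at most $\omega_m(C\Ha+M')$. We use this bound for the boxes adjacent to the circle. In the third case we also use it for the inner boxes meeting $\{\lambda>-2\ell^{-\beta}\}$. These exceptional boxes have total mass $o(1)$.

For every other box in question, $\Omega$ lies in the corresponding region of Lemma \ref{L:geo} (3). If that region is outside $U$, then $\langle h\rangle_\Omega\le M$. Otherwise, apart from width $O(L^2)$, $\Omega$ consists of complete regular annuli of a single index $m'$, which is $m-1$, $m+2$ or $m^*$ in the three cases. Hence $\langle h\rangle_\Omega\le\omega_{m'}\Hr+o(1)\omega_m\Ha$. Summing over the boxes proves the lemma.
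\end{proof}

\section{The Hausdorff dimension}
\begin{Pro}\label{P:dim}
$\dim_HK<2$.
\end{Pro}
\begin{proof}
{\bf Step 1: The weights.}
For a sequence $(\omega_m)_{m\ge0}$ and $m\ge1$, put
\[
(P\omega)_m=\tfrac12\omega_{m-1}+\tfrac{1-\beta}2\omega_{m+2}+\tfrac\beta2\omega_{m^*}.
\]
For $m>D$ the mean step of this Markov operator is $(1-\beta D)/2=-1$. Hence there are $\varepsilon,\varepsilon_1>0$ such that $e_m=e^{\varepsilon m}$ satisfies $(Pe)_m\le(1-\varepsilon_1)e_m$ for $m>D$. Also $g_m=4^{-m}$ satisfies $Pg\ge2g$.

Put $\omega_m=1-\frac12g_m+\varepsilon_0e_m$. Then $P\omega-\omega\le-\frac12g+\varepsilon_0(Pe-e)$. We choose $\varepsilon_0$ so small that the right-hand side is negative for $1\le m\le D$. It follows that
\begin{equation}\label{e:drift}
P\omega\le(1-\varepsilon_2)\omega
\end{equation}
with an absolute constant $\varepsilon_2>0$. For small $\varepsilon$ and $\varepsilon_0$ these weights satisfy the conditions of \S4, and $\omega_m\ge\frac12$.

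\medskip\noindent{\bf Step 2: The function.}
Let $\eta=L^{-2}$ and $0<\tau<1$, and put
\[
h(z)=\Bigl(\tau+\frac{\dist(z,K)}{q(z)}\Bigr)^{-\eta}.
\]
Then $h$ is bounded and $\Ha<\infty$. For $z\in B(c_i,2)$, a nearest point of $K$ lies in $K\cap U_i$, and this set is rotation invariant. Also $K$ is a compact subset of $U$. So (H1) holds with $M$ independent of $\tau$.

Let $z\in A_j$. If $\dist(z,K)\ge q(z)/\ell$, then $h(z)\le\ell^\eta\le2$. Otherwise, let $z'\in K$ be a nearest point. On the segment $[z,z']$ the quantity $|\cdot-c_i|^\ell$ changes by a factor less than $3$. So $G$ extends to this segment, with $|G'|\le C\ell\,|G(z)-x_j|/q(z)$. Moreover $G(z')\in K$, by the alternative in Step 5 of \S3. Hence
\[
\frac{\dist(G(z),K)}{q(G(z))}\le C\ell\,\frac{|G(z)-x_j|}{q(G(z))}\cdot\frac{\dist(z,K)}{q(z)} .
\]
Since $(C\ell)^\eta=1+o(1)$, in both cases we have
\begin{equation}\label{e:hdim}
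h(z)\le2+(1+o(1))\Bigl(1+\frac{|G(z)-x_j|}{q(G(z))}\Bigr)^{\eta}h(G(z)).
\end{equation}
This gives (H2). On an affine component, a nearest point of $K$ lies in the same component, and $|F'|\,q\le2\ell R^5$. The same computation gives (H3).

\medskip\noindent{\bf Step 3: Conclusion.}
Let $A$ be a regular annulus of index $m$. By Lemma \ref{L:geo} (1), the cells with $L^6/\ell\le\sigma_Q\le\ell^{-\beta}/L$ fill a proportion $1-\beta+o(1)$ of $A$. Those with $L\ell^{-\beta}\le\sigma_Q\le1/L$ fill a proportion $\beta+o(1)$. On both kinds of cells, \eqref{e:hdim} gives $h\le2+(1+o(1))h\circ G$. The remaining cells contribute $o(1)\omega_m\Ha$.

By Lemma \ref{L:sharp} and \eqref{e:drift},
\[
\langle h\rangle_A\le(P\omega)_m\Hr+\mathcal E_m\le\bigl((1-\varepsilon_2+o(1))\Hr+M'\bigr)\omega_m .
\]
Therefore $\Hr\le M'$ when $\ell$ is large. By Lemma \ref{L:crude} and \eqref{e:Ui}, we get $\int_Uh\,dA\le M'$ uniformly in $\tau$.

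For small $\tau$, the $\tau^2$-neighborhood of $K$ lies in $U$. At each of its points, either $q<\tau$ or $h\ge(2\tau)^{-\eta}$. So its area is at most $M'\tau^\eta$. Hence the upper box dimension of $K$ is at most $2-\eta/2$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}
The main point is the following.

\begin{Pro}\label{P:Pi}
There is a continuous map $\Pi:\C\to\C$ with these properties. It is the identity outside $U$, it is locally Lipschitz outside $K$, it satisfies $|\Pi(z)-z|\le q(z)/2$, and
\[
\int_{U\setminus K}\frac{(\Lip\Pi)^2}{q^2}\,dA<\infty .
\]
\end{Pro}
\begin{proof}
{\bf Step 1: Collapsing in one annulus.}
We use three piecewise linear functions on $\mathbb R$.
\begin{itemize}
\item $\phi$ is the identity outside $[-3\beta L,0]$, vanishes on $[-2\beta L,0]$, and has slope $3$ on $[-3\beta L,-2\beta L]$.
\item $\psi$ vanishes on $[-2,2]$, is linear on $[2,2\pi-2]$, and satisfies $\psi(\theta+2\pi)=\psi(\theta)+2\pi$.
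\item $\chi$ is $1$-Lipschitz, equals $1$ on $[-2\beta L,0]$, and vanishes outside $[-2\beta L-1,1]$.
\end{itemize}
For $\xi=t+\sqrt{-1}\,\theta$ put
\[
p(\xi)=\phi(t)+\sqrt{-1}\,\bigl(\theta+\chi(t)(\psi(\theta)-\theta)\bigr).
\]
This map is $5$-Lipschitz and commutes with translation by $2\pi\sqrt{-1}$. It moves points by at most $L/2$. It is the identity outside the strip $-3\beta L<t<1$, and it is constant on the rectangle $[-2\beta L,0]\times[-2,2]$.

Let $A_j$ be regular of index $m$. We use on it the coordinate $\xi$ defined by
\[
G(z)=x_j+(c_m-x_j)e^\xi .
\]
On the strip $-3\beta L-1\le t\le2$, the correspondence $\xi\mapsto\ell\log(z-c_i)$ is conformal with derivative $1+O(1/R)$. It commutes with translation by $2\pi\sqrt{-1}$. By Lemma \ref{L:geo} (1), this strip corresponds to a subannulus of $A_j$.

So $p$ defines a self-map of the closed subannulus $E_j$ given by $-3\beta L\le t\le1$, and this map is the identity on $\partial E_j$. Let $E$ be the union of all the $E_j$, for $i=1,2,3$. Let $\Pi_0$ be the resulting map on $E$, extended by the identity. On $E$ we have $\Lip\Pi_0\le6$ and $|\Pi_0(y)-y|\le Lq(y)/\ell$.

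Define a weight $\mu$ on $\C$ as follows. In each regular annulus, put $\mu=0$ where
\[
-2\beta L+1\le t\le-1,\qquad|\theta|\le1.9\pmod{2\pi},
\]
and put $\mu=7$ on the rest of $\{-3\beta L-1\le t\le2\}$. Elsewhere put $\mu=1$. In particular $\mu=1$ on $\mathcal S$. For $z\notin K$ let
\[
h_\infty(z)=\prod_n\mu(F^n(z))^2,
\]
where $n\ge0$ runs over the finitely many times at which $F^n(z)$ is defined.

\medskip\noindent{\bf Step 2: Lifting.}
Let $y=F^n(z)\in E$. By Lemmas \ref{L:orb} and \ref{L:geo} (6), the disc $B_y\subset V$ contains no critical value of $F^n$. Let $\varphi$ be the inverse branch of $F^n$ on $B_y$ with $\varphi(y)=z$. Put
\[
\Pi_n(z)=\varphi(\Pi_0(y)),\qquad \varrho_n(z)=|\varphi'(y)|\,q(y)/\ell .
\]
Outside $F^{-n}(E)$ let $\Pi_n$ be the identity. The map $\Pi_n$ is continuous. This includes the points where $F^n(z)$ is critical, because $\varphi(B_y)$ shrinks to such a point as $z$ approaches it. For $z\in F^{-n}(E)$, Koebe's theorem gives:
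\begin{itemize}
\item[(a)] $|\Pi_n(z)-z|\le2L\varrho_n(z)$ and $\Lip\Pi_n(z)\le7$;
\item[(b)] $F^n$ is defined and univalent on $B(z,L^2\varrho_n(z)/16)$;
\item[(c)] $F^{n+1}$ is not injective on $B(z,7\varrho_n(z))$.
\end{itemize}
For (c), rotate $y$ by $2\pi/\ell$ about its critical point and apply $\varphi$.

\medskip\noindent{\bf Step 3: Composing.}
Put $\Pi^T=\Pi_0\circ\Pi_1\circ\cdots\circ\Pi_T$. Given $z$, let $z_{T+1}=z$ and $z_n=\Pi_n(z_{n+1})$. Call a time $n\le T$ \emph{active} if $F^n(z_{n+1})\in E$, and then write $\varrho_n=\varrho_n(z_{n+1})$.

Let $n<n'$ be consecutive active times. Then $z_{n+1}=z_{n'}$. By (a) and (b), $F^{n+1}$ is univalent on $B(z_{n+1},L^2\varrho_{n'}/20)$. So (c) gives
\begin{equation}\label{e:decay}
\varrho_{n'}\le140\,L^{-2}\varrho_n .
\end{equation}

Now let $n$ be any time with $z_{n+1}\ne z$, and let $n'$ be the first active time after $n$. By (a) and \eqref{e:decay}, $|z-z_{n+1}|\le3L\varrho_{n'}$. Hence by (b),
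\begin{equation}\label{e:univ}
F^{n+1}\text{ is defined and univalent on }B\bigl(z,\tfrac L{60}|z-z_{n+1}|\bigr).
\end{equation}
By Koebe's theorem, $F$ is then defined and univalent on a disc about $F^n(z)$ of radius $C^{-1}L|F^n(z)-F^n(z_{n+1})|$. So these two points lie in the same component of $U$. If the component is some $U_i$, the radius of the disc is at most $2\pi q(F^n(z))/\ell$. Therefore
\begin{equation}\label{e:close}
|F^n(z)-F^n(z_{n+1})|\le\frac{C\,q(F^n(z))}{\ell L}.
\end{equation}

In a regular annulus, \eqref{e:close} means that the $\xi$-coordinates of the two points differ by $O(1/L)$. Because of the margins in the definition of $\mu$, we obtain
\[
\Lip\Pi_n(z_{n+1})\le\mu(F^n(z))\qquad(z\notin K).
\]
Here the right-hand side is read as $1$ if $F^n(z)$ is undefined. Near a point outside $K$, the maps $\Pi^T$ are independent of $T$ for large $T$, and they satisfy $(\Lip\Pi^T)^2\le h_\infty$. Taking $n=0$ above also gives $|\Pi^T(z)-z|\le q(z)/2$ for all $z$.

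We show that $\Pi^T$ converges uniformly. Let $T<T'$, let $z'=\Pi_{T+1}\circ\cdots\circ\Pi_{T'}(z)$, and suppose that $r=|z-z'|>0$. By \eqref{e:univ}, $F^{T+1}$ is defined and univalent on $B(z,2r)$. So $r\le\epsilon_T$, where $\epsilon_T$ is the largest radius of a disc contained in $F^{-T}(U)$. Since $K$ has no interior, $\epsilon_T\to0$.

Let a point of the segment $[z,z']$ have $k\ge1$ active times for $\Pi^T$. Apply (c) at the last of them, and then use \eqref{e:decay}. This gives $r\le7(140L^{-2})^{k-1}R^4$, and hence $7^k\le M'r^{-1/2}$. At the inactive times $\Pi_n$ is locally the identity, because critical points are excluded by the univalence of $F^{T+1}$ and by \eqref{e:close}. Thus $\Lip\Pi^T\le M'r^{-1/2}$ on the segment, and
\[
|\Pi^{T'}(z)-\Pi^T(z)|=|\Pi^T(z')-\Pi^T(z)|\le M'\epsilon_T^{1/2}.
\]
The limit $\Pi$ is continuous and has all the required properties, except possibly the last. Outside $K$ it satisfies $(\Lip\Pi)^2\le h_\infty$.

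\medskip\noindent{\bf Step 4: The energy.}
Let $h=h_\infty$ at the points whose orbits leave $U$ by time $T$, and let $h=0$ elsewhere. We apply \S4 with $\omega_m=\kappa^m$, where $\kappa=4/5$.

The function $h$ is bounded and vanishes near the critical points, so $\Ha<\infty$. It is rotation invariant on each $B(c_i,2)$ and equals $1$ outside $U$. On the affine components $h\le h\circ F$. Since $\mu=1$ on $\mathcal S$, the alternative in Step 5 of \S3 gives
\[
h\le\mu^2\,h\circ G
\]
on each $A_j$. So (H1)--(H3) hold with $M=1$, independently of $T$.

Let $Q$ be a cell as in Lemma \ref{L:sharp}, and suppose that $\sigma_Q>\ell^{-\beta}/L$. On $Q$ we have $-2\beta L+1\le t\le-1$. On $Q^-$ we have $\cos\theta\ge-o(1)$, by \eqref{e:wall}. Hence $\mu=0$ on $Q^-$. So the third case of Lemma \ref{L:sharp} is never needed, and every cell as in that lemma satisfies
\[
\langle h\rangle_Q\le\bigl(\max_Q\mu^2\bigr)\,\tfrac12(\kappa^{-1}+\kappa^2)\,\omega_m\Hr+\mathcal E_m .
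\]
Here $\frac12(\kappa^{-1}+\kappa^2)=0.945$. The cells on which $\mu\not\equiv1$ fill a proportion $3\beta+o(1)$ of a regular annulus, and $\mu^2\le49$ on them. The cells not covered by Lemma \ref{L:sharp} fill a proportion $o(1)$. Therefore
\[
\Hr\le\bigl(0.945\,(1+144\beta)+o(1)\bigr)\Hr+M'\le0.97\,\Hr+M'.
\]
By Lemma \ref{L:crude}, $\Ha+\Hf\le M'$ uniformly in $T$.

Let $T\to\infty$. The mean of $h_\infty1_{\C\setminus K}$ on a cell of index $m$ is then at most $M'\kappa^m$, and its mean on an affine component is finite. The number of cells of any given index is at most $M'$. Hence $\int_{U\setminus K}h_\infty\, q^{-2}\,dA<\infty$.
\end{proof}

\medskip\noindent{\bf Proof of Theorem \ref{T2}.}
Let $f$ be the polynomial given by Proposition \ref{P:str}. By \S2.2 it suffices to prove both statements for $K$, with $c=c_1$.

Let $\Gamma$ be a rectifiable Jordan curve in $\C\setminus K$ surrounding $c_1$. Since $|\Pi(z)-z|\le|z-c_1|/2$, the curve $\Pi(\Gamma)$ winds once around $c_1$, and $|\Pi(z)-c_1|\ge|z-c_1|/2$. Hence
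\begin{equation}\label{e:wind}
\int_\Gamma\frac{\Lip\Pi(z)}{|z-c_1|}\,|dz|\ge\pi .
\end{equation}
By Proposition \ref{P:Pi}, this density is square integrable on bounded subsets of $\C\setminus K$. This proves (1).

The map $\Pi-\mathrm{id}$ is continuous, has compact support, and belongs to $W^{1,2}(\C\setminus K)$. Suppose that it belongs to $W^{1,2}(\C)$. Then $\Pi$ is absolutely continuous on almost every circle centered at $c_1$. Since $K$ has zero area by Proposition \ref{P:dim}, almost every such circle meets $K$ in a set of length zero. So \eqref{e:wind} holds for almost every such circle.

By the Cauchy--Schwarz inequality, the integral in Proposition \ref{P:Pi} is then at least $\frac\pi2\int_0^1dr/r=\infty$. This is a contradiction. Hence the real or the imaginary part of $\Pi-\mathrm{id}$ proves (2). \qed

\medskip\noindent{\bf Proof of Theorem \ref{T1}.}
Part (1) follows from Propositions \ref{P:str}, \ref{P:cantor} and \ref{P:dim}, together with \S2.2. Part (2) follows from Theorem \ref{T2} (1) and Lemma \ref{L:slit}. \qed

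\section{Proofs of Corollaries}
Let $\phi$ be a conformal map of $X_\J$ onto a bounded domain.

\medskip\noindent{\bf Proof of Corollary \ref{C1}.}
The complement of $\phi(X_\J)$ has interior points. So it has positive area and is not a Cantor set, and $\phi$ does not extend to a homeomorphism of $\Ch$. The boundary components of $\phi(X_\J)$ are the cluster sets of $\phi$ at the points of $\J$. The outer one is not a point, so $\phi$ has no limit at the corresponding point of $\J$. Finally, $\J$ has zero area by Theorem \ref{T1} (1). \qed

\medskip\noindent{\bf Proof of Corollary \ref{C2}.}
If $g:X_E\to X_\J$ is a quasiconformal homeomorphism, then $\phi\circ g$ has bounded image. It cannot extend to a homeomorphism of $\Ch$, so $E$ is not quasiconformally removable. \qed

\medskip\noindent{\bf Proof of Corollary \ref{C3}.}
By Theorem \ref{T2} (2) and Proposition \ref{P:OA}, there is a non-affine homeomorphism of $\C$ which is conformal off $\J$. If it were quasiconformal, it would be conformal, because $\J$ has zero area. \qed

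\section{Remarks}
The construction needs a very large degree, and the bound it gives for the dimension is very close to two. Cantor Julia sets of polynomials of degree at most three are removable, and so are Cantor sets of dimension less than one. We do not know how close to these limits non-removability can occur.

\medskip
{\it Question.} Is there a non-removable Cantor Julia set of a quartic polynomial? Are there non-removable Cantor Julia sets of dimension arbitrarily close to one?

\end{document}
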